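# Reconstructing Noncommutative Skew Circuits and Linear Grammars in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time algorithm that reconstructs a noncommutative skew circuit from black-box evaluations of the polynomial it computes. It works for every circuit, asks its queries non-adaptively, and returns a skew circuit. Such an algorithm was known for algebraic branching programs, which are exponentially weaker. We extend the result to weighted linear context-free grammars, which we recover exactly, on words of all lengths, in time polynomial in the size of the grammar. We also show that one rank parameter determines skew circuit size up to a polynomial, an analogue of Nisan's characterization of branching programs. Consequently minimum skew circuits can be approximated efficiently, and limits of small skew circuits have small skew circuits.

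## 1 Introduction

The complexity of polynomials in noncommuting variables has been studied since Hyafil (1977). Its best understood model is the algebraic branching program (ABP), which builds monomials from left to right. Nisan (1991) showed that the size of a smallest homogeneous ABP is given by the ranks of the Hankel matrices of the polynomial. The same linear algebra yields deterministic identity testing (Raz and Shpilka, 2005) and a polynomial-time algorithm that learns an unknown ABP from queries (Beimel et al., 2000; Klivans and Shpilka, 2006).

The next natural model is the *skew circuit*, which may multiply by a variable on either side. In commuting variables this adds no power. In noncommuting variables it adds a great deal: Nisan's palindrome polynomial has a linear-size skew circuit and needs an ABP of exponential size. Limaye, Malod and Srinivasan (2016) proved exponential lower bounds for skew circuits. To our knowledge, it has remained open whether they can be reconstructed efficiently and whether a rank characterizes their size. The known reconstruction algorithms run in time polynomial in the Hankel rank, which is already exponential for palindromes.

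In this paper we answer both questions. We also treat weighted linear context-free grammars, which are skew circuits in which cycles are allowed.

Our approach cuts each monomial into a left end, a middle and a right end. Contracting the two ends against products of linear forms leaves a function of the middle. With $\Gamma$ left ends and $\Gamma$ right ends we obtain $\Gamma^2$ functions, but for a small skew circuit their span grows only linearly in $\Gamma$. So some entry of this grid is a combination of the others. When the ends are generic, symmetry forces *every* entry to be a combination of the others. These relations can be read as the rules of a grammar, and the weights are ratios of observed matrices. Grammars with cycles need a second argument, to show that finitely many relations determine the series at all lengths.

The paper has three results.

1. Skew circuits can be reconstructed in randomized polynomial time in the standard black-box model (Theorem 1).
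2. So can weighted linear grammars, exactly and at all lengths (Theorem 2).
3. A rank parameter, the *grid number*, is polynomially equivalent to skew circuit size and can be tested efficiently (Theorem 3 and Proposition 3).

The output may be polynomially larger than the target, and we do not optimize exponents. Our queries are exact evaluations on matrices. We do not claim learnability in Angluin's model of word queries and counterexamples.

Section 2 reviews earlier work. Section 3 sets up the model and proves the reconstruction theorems. Section 4 gives the characterization and the test. Section 5 contains applications, and Section 6 concludes.

## 2 Background

Section 2.1 concerns branching programs, Section 2.2 stronger circuit models, and Section 2.3 grammars.

### 2.1 Branching programs and weighted automata

A series is computed by a weighted automaton exactly when its Hankel matrix has finite rank (Carlyle and Paz, 1971; Fliess, 1974). The transition matrices then have the form $H_aH^{-1}$, where $H$ is an invertible block of the Hankel matrix and $H_a$ is that block with a letter inserted. This formula underlies the learner of Beimel et al. (2000). It is also used to identify hidden Markov models (Hsu, Kakade and Zhang, 2012) and misclassification models (Hu, 2008). We use it as our last step. The work lies in finding a small space to which it applies.

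A black box for a noncommutative polynomial evaluates it on matrices (Bogdanov and Wee, 2005). We only need superdiagonal matrices, the substitution used by Forbes and Shpilka (2013).

### 2.2 Skew circuits and beyond

The work closest to ours is Limaye, Malod and Srinivasan (2016). They bound the rank of a matrix of exponential size that separates the ends of a monomial from its middle. Our Lemma 3 is in the same spirit. We apply it to grids of polynomial size, and we prove a converse.

Lagarde, Malod and Perifel (2019) extended Nisan's characterization to circuits in which all parse trees have the same shape. A skew circuit may use exponentially many shapes, and they may cancel. Recent preprints give hitting sets for ABPs (Bhardwaj et al., 2026) and announce exponential lower bounds for general noncommutative circuits (arXiv:2612.06725). We do not use these results.

### 2.3 Learning grammars

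After Angluin (1987) showed how to learn finite automata, efficient algorithms for grammars took two main routes. One gives the learner access to parse trees (Sakakibara, 1990; Marušić and Worrell, 2015). The other restricts the grammar, for example to even linear grammars (Takada, 1988) or deterministic linear grammars (de la Higuera and Oncina, 2002). For weighted grammars without parse trees, Bailly et al. (2013) proposed low-rank matrix completion, with no polynomial-time recovery guarantee. We allow all linear grammars, including ambiguous ones, and observe no parse trees. In exchange our queries are stronger than word queries.

Two ideas in our proofs have precedents. Recursion (3) below has the form of the two-dimensional state equation of Fornasini and Marchesini (1978). Doing linear algebra over a noncommutative ring of series follows the treatment of multitape automata by Harju and Karhumäki (1991) and Worrell (2013).

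## 3 Model and identification strategy

Section 3.1 shows that one linear condition identifies a grammar. Section 3.2 shows that random data satisfy the condition. Section 3.3 gives the algorithms.

### 3.1 Identification from a closed pair

Fix a field $K$ and an alphabet $\Sigma$ of $m$ letters, with empty word $\varepsilon$. A *series* is a function $f:\Sigma^*\to K$. We identify it with $\sum_w f(w)x_w$, in noncommuting variables $x_a$, $a\in\Sigma$. A *polynomial* is a series with finite support.

A *skew circuit* has leaves labelled by variables or constants, and sum and product gates of fan-in two. Every product gate has a leaf as one of its two children. Its size is its number of nodes.

A *grammar of size $k$* consists of a row $\alpha\in K^{1\times k}$, a column $c\in K^k$, and matrices $A_a,B_a\in K^{k\times k}$. It *generates* $f=\alpha Y$, where $Y$ is the unique column of series satisfying

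$$Y=c+\sum_a x_aA_aY+\sum_a B_aYx_a. \tag{1}$$

Equivalently, $Y(\varepsilon)=c$, and $Y(w)=A_aY(w')+B_bY(w'')$ whenever $w=aw'=w''b$. Thus $f(w)$ is the total weight of the derivations of $w$ using rules $N\to aN'$, $N\to N'a$ and $N\to\varepsilon$. Longer linear rules reduce to these by adding a linear number of nonterminals.

We work under one of the following assumptions, with $n,s,k\ge1$ known.

**Assumption 1 (CIRC).** *$f$ has degree at most $n$ and is computed by a skew circuit of size at most $s$.*

**Assumption 2 (GRAM).** *$f$ is generated by a grammar of size $k$.*

One can always take $n=s$, since each product gate raises the degree by at most one.

**Lemma 1.** *(i) A polynomial with a skew circuit of size $s$ is generated by a grammar of size at most $s+1$. (ii) Given a grammar of size $k$ for $f$, one can efficiently build a skew circuit of size $O(mnk^2)$ for the part of $f$ of degree at most $n$.*

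**Proof.** (i) Let $\mathcal Y$ be the span of $1$ and the polynomials computed at the nodes. By induction over the circuit, every member of $\mathcal Y$ is a constant plus $\sum_a x_ay_a+\sum_a y'_ax_a$ with $y_a,y'_a\in\mathcal Y$. So a basis of $\mathcal Y$ satisfies a system of the form (1).

(ii) By (1), each homogeneous part of $Y$ is obtained from the preceding one with $O(mk^2)$ skew gates. ∎

#### Queries

A *pattern* of length $p$ is a sequence $u=\ell_1\cdots\ell_p$ of vectors in $K^\Sigma$. We identify letters with unit vectors, so words are patterns. A *query* returns

$$f(u)=\sum_{w\in\Sigma^p}f(w)\,\ell_1(w_1)\cdots\ell_p(w_p).$$

This is the $(0,p)$ entry of $f$ evaluated at the $(p+1)\times(p+1)$ matrices $X_a=\sum_i\ell_i(a)E_{i-1,i}$, where the $E_{i,j}$ are the matrix units. So a query costs one call to the usual black box.

For patterns $u,v$, let $f[u,v]$ be the series $w\mapsto f(uwv)$. It is linear in each vector of $u$ and $v$. For sets of patterns $U,V$, let $f[U,V]$ be the span of the $f[u,v]$ with $u\in U$ and $v\in V$. Prefixes and suffixes always include $\varepsilon$ and the whole pattern.

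Linear dependence is unaffected by extending the field, and we extend it without comment. A property is *generic* if it holds on a nonempty Zariski-open set over the algebraic closure $\bar K$. A *random* pattern has independent coordinates, uniform on a finite set $S\subseteq K$. We use the Schwartz–Zippel lemma: a nonzero polynomial of degree $e$, over any extension of $K$, vanishes at a random point with probability at most $e/|S|$.

#### Closed pairs

Let $U,V$ be finite sets of patterns containing $\varepsilon$. Put $U^+=U\cup U\Sigma$ and $V^+=V\cup\Sigma V$. We call $(U,V)$ *closed* if

$$f[U^+,V^+]=f[U^+,V]+f[U,V^+]. \tag{2}$$

Let $\mathcal Q$ be a finite-dimensional space of series. A member $y$ has *left type* if $y[a,\varepsilon]\in\mathcal Q$ for all letters $a$. It has *right type* if $y[\varepsilon,b]\in\mathcal Q$ for all letters $b$. We call $\mathcal Q$ *stable* if it is spanned by members of these two types.

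**Lemma 2.** *(i) Every member of a stable space $\mathcal Q$ is generated by a grammar of size $\dim\mathcal Q$. If all members vanish at $\varepsilon$, then $\mathcal Q=0$. (ii) If $(U,V)$ is closed, then $f[U^+,V^+]$ is stable and contains $f$.*

**Proof.** (i) Choose a basis $Y=(y_1,\dots,y_r)^\top$ and assign one valid type to each $y_i$. If $y_i$ has left type, let row $i$ of $A_a$ be the coordinates of $y_i[a,\varepsilon]$, and let row $i$ of $B_a$ be zero. If it has right type, let row $i$ of $B_b$ be the coordinates of $y_i[\varepsilon,b]$, and let row $i$ of $A_b$ be zero. With $c=Y(\varepsilon)$, equation (1) holds. If $c=0$, its solution is $Y=0$.

(ii) For $y=f[u,v]$ we have $y[a,\varepsilon]=f[ua,v]$ and $y[\varepsilon,b]=f[u,bv]$. So $y$ has left type when $(u,v)\in U\times V^+$, and right type when $(u,v)\in U^+\times V$. By (2) these series span. Finally, $f=f[\varepsilon,\varepsilon]$. ∎

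The next lemma is the only place where we examine derivations. Write $A(\ell)=\sum_a\ell(a)A_a$ and $B(\ell)=\sum_a\ell(a)B_a$. Define matrices of series by

$$M(\ell)=\Big(I-\sum_a x_aA_a\Big)^{-1}B(\ell),\qquad M_v=M(\ell'_q)\cdots M(\ell'_1)\quad\text{for } v=\ell'_1\cdots\ell'_q,$$

with $M_\varepsilon=I$. Let $Z(v)$ be the span of the entries of the columns $Y[\varepsilon,v']$, where $v'$ runs over the prefixes of $v$.

**Lemma 3.** *Under Assumption 2, for all patterns $u=\ell_1\cdots\ell_p$ and $v$, we have entrywise*

$$Y[u,v]\equiv\sum_{i=0}^{p-1}M_v(\ell_1\cdots\ell_i)\;Y[\ell_{i+1}\cdots\ell_p,\varepsilon]\pmod{Z(v)}.$$

**Proof.** We induct on $|u|+|v|$. The claim is immediate if $u$ or $v$ is empty. Otherwise write $u=\ell_1u'$ and $v=v'\ell'$. Equation (1) gives

$$Y[u,v]=A(\ell_1)\,Y[u',v]+B(\ell')\,Y[u,v']. \tag{3}$$

From $M_v=M(\ell')M_{v'}$ we get $M_v=B(\ell')M_{v'}+\sum_ax_aA_aM_v$. Hence $M_v(\varepsilon)=B(\ell')M_{v'}(\varepsilon)$, and for $i\ge1$,

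$$M_v(\ell_1\cdots\ell_i)=B(\ell')M_{v'}(\ell_1\cdots\ell_i)+A(\ell_1)M_v(\ell_2\cdots\ell_i).$$

Apply the induction hypothesis to both terms of (3), and use $Z(v')\subseteq Z(v)$. ∎

### 3.2 Finding a closed pair

We first reduce random choices to generic ones.

**Lemma 4.** *Let $U,V$ be indexed families of patterns whose coordinates are fixed elements of $K$ or coordinates of a parameter $\theta$. Suppose that $|u|+|v|\le\lambda$ on $U^+\times V^+$, and that $U^+\times V^+$ has at most $d$ members. If $(U,V)$ is closed for generic $\theta$, then for random $\theta$ it is closed with probability at least $1-\lambda d/|S|$.*

**Proof.** Let $r\le d$ be the maximum over $\theta$ of $\dim f[U^+,V^+]$. The maximum is attained generically, so at some $\theta$ the right side of (2) has dimension $r$. Consider the matrix $(f(uwv))$, with rows indexed by $(U^+\times V)\cup(U\times V^+)$ and columns by words $w$. One of its $r\times r$ minors is then a nonzero polynomial in $\theta$, of degree at most $\lambda r$. Equation (2) holds wherever this minor does not vanish. ∎

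#### 3.2.1 Polynomials

A *$\Gamma$-grid of shape $(p,q)$* consists of $\Gamma$ patterns $u_i$ of length $p$ and $\Gamma$ patterns $v_j$ of length $q$, over $\bar K$. Its *entries* are the $\Gamma^2$ series $f[u_i,v_j]$.

The *grid number* $\gamma(f)$ is the least $\Gamma\ge1$ such that the entries of every $\Gamma$-grid, of every shape with $p,q\ge1$, are linearly dependent. All larger $\Gamma$ then have the same property.

**Lemma 5.** *Under Assumption 1, $\gamma(f)\le(s+1)(n+1)$.*

**Proof.** By Lemma 1, $f$ has a grammar of size at most $k=s+1$. Put $\Gamma=k(n+1)$. If $p+q>n$, all entries of a grid vanish. Otherwise, Lemma 3 puts them in the span of the entries of $Y$, of the $Y[u',\varepsilon]$ for nonempty suffixes $u'$ of the $u_i$, and of the $Y[\varepsilon,v']$ for nonempty prefixes $v'$ of the $v_j$. This span has dimension at most

$$k(1+\Gamma p+\Gamma q)\le k+k\Gamma n<\Gamma^2. \qquad ∎$$

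**Proposition 1.** *Let $f$ be any polynomial of degree at most $n$, and let $\Gamma\ge\gamma(f)$. Let $U$ consist of the prefixes of $\Gamma$ patterns $u^1,\dots,u^\Gamma$ of length $n$. Let $V$ consist of the suffixes of $\Gamma$ patterns $v^1,\dots,v^\Gamma$ of length $n$. Then $(U,V)$ is closed for a generic choice of these $2\Gamma$ patterns.*

**Proof.** *Step 1: in a generic grid, each entry is a combination of the others.* Fix a shape, and let $r<\Gamma^2$ be the largest dimension spanned by the entries of a $\Gamma$-grid of that shape. Some set of $r$ positions carries independent entries for one grid, and hence for a generic grid. These entries then form a basis of the span. So there is a position whose entry is generically a combination of the other entries. Permuting the $u_i$ and permuting the $v_j$ preserves genericity, and can move this position to any other.

*Step 2: closedness.* Let $\mathcal R$ be the right side of (2). We must show that $f[ua,bv]\in\mathcal R$ for all $u\in U$, $v\in V$ and letters $a,b$. Say $u$ is the prefix of $u^i$ of length $p-1$, and $v$ is the suffix of $v^j$ of length $q-1$. We may assume $p+q\le n$, since otherwise the series is zero.

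Take new vectors $\ell,\ell'$ and form a grid of shape $(p,q)$. Its left patterns are $u\ell$, in place $i$, and the prefixes of length $p$ of the $u^{i'}$ with $i'\neq i$. Its right patterns are $\ell'v$, in place $j$, and the suffixes of length $q$ of the $v^{j'}$ with $j'\ne j$.

The coordinates of this grid are distinct coordinates of $(\theta,\ell,\ell')$, where $\theta$ lists the original $2\Gamma$ patterns. By Step 1 there is a nonzero polynomial $P(\theta,\ell,\ell')$ such that, wherever $P\neq0$, the entry $f[u\ell,\ell'v]$ is a combination of the other entries.

All the other entries lie in $\mathcal R$. Those in row $i$ lie in $f[U^+,V]$, those in column $j$ lie in $f[U,V^+]$, and the rest lie in $f[U,V]$.

For generic $\theta$, the polynomial $P(\theta,\cdot,\cdot)$ is nonzero. Then $f[u\ell,\ell'v]\in\mathcal R$ for a Zariski-dense set of $(\ell,\ell')$. This series is bilinear in $(\ell,\ell')$, and $\mathcal R$ does not depend on them. So it lies in $\mathcal R$ for all $(\ell,\ell')$, and in particular for letters. There are finitely many pairs $(u,v)$, so a generic $\theta$ works for all of them. ∎

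#### 3.2.2 Grammars

For an infinite series, the argument above fails at the longest patterns of $U$ and $V$. We instead choose $V$ first, and show that a small $V$ works for left patterns of every length.

Throughout this subsection Assumption 2 holds, and $V$ consists of the suffixes of $k$ random patterns of length $k-1$. Put

$$Z=\sum_{v\in V^+}Z(v),\qquad D=(m+2)k^4.$$

We have $|V^+|\le(m+1)k^2$, and members of $V^+$ have length at most $k$. Hence $\dim Z\le k(1+k|V^+|)\le D$.

**Lemma 6.** *With probability at least $1-k^2/|S|$ over $V$, the following holds for every $p\ge0$. There are a nonzero polynomial $\Delta_p$, polynomials $\sigma^{p,v}_{j,v'}$, and $Z$-valued polynomial maps $E_{p,v}$, all in the coordinates of $u=\ell_1\cdots\ell_p$, such that for all $v\in V^+$,*

$$\Delta_p(u)\,f[u,v]=\sum_{j=0}^{p-1}\sum_{v'\in V}\sigma^{p,v}_{j,v'}(u)\,f[\ell_{j+1}\cdots\ell_p,v']+E_{p,v}(u). \tag{4}$$

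**Proof.** *Step 1: a ring of skew series.* Let $\xi_i=(\xi_{i,a})_{a\in\Sigma}$, for $i\in\mathbb Z$, be vectors of commuting indeterminates. Let $F$ be the field they generate over $K$, and let $\tau$ be its $K$-automorphism $\xi_i\mapsto\xi_{i+1}$. Let $O$ be the ring of series $\sum_{i\ge0}c_iz^i$ with $c_i\in F$ and $zc=\tau(c)z$.

An element of $O$ with $c_0\ne0$ is a unit. So $\mathfrak m=Oz=zO$ is the Jacobson radical, $O/\mathfrak m=F$, and every nonzero left ideal is $Oz^i$ for some $i$. By induction on $k$, projecting onto one coordinate, every left submodule of $O^{1\times k}$ is generated by at most $k$ elements.

The map

$$\varphi(g)=\sum_{i\ge0}g(\xi_1\cdots\xi_i)\,z^i$$

is a $K$-algebra homomorphism from series to $O$. We apply it entrywise to matrices.

*Step 2: $V$ generates a module.* Put $\rho_v=\alpha M_v$. This row is multilinear in $v$ and satisfies $\rho_{bv}=\rho_vM(b)$. Let $\mathcal N\subseteq O^{1\times k}$ be the left module generated by the $\varphi(\rho_w)$ for all words $w$. It contains $\varphi(\rho_v)$ for every pattern $v$ over $K$.

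The quotient $\bar{\mathcal N}=\mathcal N/\mathfrak m\mathcal N$ is an $F$-vector space of dimension $r\le k$. Right multiplication by $\varphi(M(b))$ is an $O$-linear map of $\mathcal N$ to itself, so it induces an $F$-linear map of $\bar{\mathcal N}$. The span of the classes coming from words of length at most $q$ therefore grows strictly with $q$ until it fills $\bar{\mathcal N}$. So there are words $w_1,\dots,w_r$ of length at most $k-1$ whose classes form a basis.

Replace each $w_j$ by the suffix of length $|w_j|$ of the $j$-th random pattern. The determinant of the resulting $r$ classes is a polynomial over $F$ in the random coordinates. It is nonzero and has degree at most $k^2$. Hence, with the stated probability, the classes coming from $V$ span $\bar{\mathcal N}$. By Nakayama's lemma, the $\varphi(\rho_{v'})$ with $v'\in V$ then generate $\mathcal N$.

*Step 3: the relation.* Fix $v\in V^+$ and write

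$$\varphi(\rho_v)=\sum_{v'\in V}\Big(\sum_{j\ge0}c_{j,v'}z^j\Big)\varphi(\rho_{v'}),\qquad c_{j,v'}\in F.$$

Comparing coefficients of $z^i$ gives

$$\rho_v(\xi_1\cdots\xi_i)=\sum_{j=0}^{i}\sum_{v'\in V}c_{j,v'}\,\rho_{v'}(\xi_{j+1}\cdots\xi_i).$$

Multiply on the right by $Y[\xi_{i+1}\cdots\xi_p,\varepsilon]$ and sum over $0\le i\le p-1$. Applying Lemma 3 to both sides gives

$$f[\xi_1\cdots\xi_p,v]\equiv\sum_{j=0}^{p-1}\sum_{v'\in V}c_{j,v'}\,f[\xi_{j+1}\cdots\xi_p,v']\pmod{Z\otimes F}.$$

This says that a linear system, with finitely many unknowns and with coefficients in $K(\xi_1,\dots,\xi_p)$, has a solution over $F$. It therefore has one over $K(\xi_1,\dots,\xi_p)$. Clearing denominators for all $v\in V^+$ at once gives (4). ∎

**Proposition 2.** *Suppose $V$ satisfies the conclusion of Lemma 6. Then there is $p\in\{0,\dots,D\}$ such that $(U,V)$ is closed when $U$ consists of the suffixes of $D$ generic patterns of length $p$.*

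**Proof.** Work over $\bar K$. Let $\mathcal E_p\subseteq Z$ be the span of all values $E_{i,v}(u)$ with $i\le p$, $v\in V^+$ and $|u|=i$. These spaces increase with $p$, and $\dim Z\le D$. So $\mathcal E_p=\mathcal E_{p+1}$ for some $p\le D$. Fix this $p$.

A generic $U$ has the following two properties.

(a) The values $E_{|u|,v}(u)$, for $u\in U$ and $v\in V^+$, span $\mathcal E_p$.

(b) For each $u\in U$, the polynomial $\ell\mapsto\Delta_{|u|+1}(u\ell)$ is nonzero.

Property (a) is an open condition. It can be met, because $\mathcal E_p$ has a basis of at most $D$ values, and the argument of each can be made a suffix of a different one of the $D$ patterns. Property (b) is generic because the $\Delta_i$ are nonzero.

Since $U$ is closed under suffixes, (4) shows that $E_{|u|,v}(u)\in f[U,V^+]$ for $u\in U$. By (a),

$$\mathcal E_{p+1}=\mathcal E_p\subseteq f[U,V^+].$$

Now take $u\in U$, $v\in V^+$, and $\ell$ with $\Delta_{|u|+1}(u\ell)\ne0$. Apply (4) to $u\ell$. Every nonempty suffix of $u\ell$ is $u'\ell$ for some $u'\in U$, so the double sum lies in $f[U^+,V]$. The last term lies in $\mathcal E_{p+1}$. Thus

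$$f[u\ell,v]\in f[U^+,V]+f[U,V^+].$$

By (b), such vectors $\ell$ span $\bar K^\Sigma$. So the same inclusion holds for every letter in place of $\ell$, which is (2). ∎

The algorithm will need to recognize linear relations among infinite series from finitely many values. Put $T(k)=(m+2)k^4+k+1$.

**Lemma 7.** *(i) A nonzero series with a grammar of size $k$ is nonzero on some word of length at most $T(k)$.*

*(ii) Let $U,V$ be any finite sets of patterns containing $\varepsilon$. Let $\tilde U$ be the set of suffixes of members of $U^+$, and let $\tilde V$ be the set of prefixes of members of $V^+$. Every member of $f[U^+,V^+]$ has a grammar of size at most $k(|\tilde U|+|\tilde V|)$.*

**Proof.** (i) Call the series $g$. Over $\bar K$, Lemma 6 with large $S$ and Proposition 2 give a closed pair for $g$ with $|u|+|v|\le D+1+k$ on $U^+\times V^+$. Suppose $g$ vanishes on all words up to that length. Then $g[u,v](\varepsilon)=g(uv)=0$ for all these pairs, and $g=0$ by Lemma 2.

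(ii) Let $\mathcal Q$ be spanned by the entries of $Y[u,\varepsilon]$ for $u\in\tilde U$ and of $Y[\varepsilon,v]$ for $v\in\tilde V$. Both index sets contain all letters. By Lemma 3, $\mathcal Q$ contains the entries of $Y[u,v]$ for all $u\in\tilde U$ and $v\in\tilde V$. So $\mathcal Q$ contains $f[U^+,V^+]$, the entries of $Y[u,\varepsilon]$ have right type, and the entries of $Y[\varepsilon,v]$ have left type. Hence $\mathcal Q$ is stable, and Lemma 2 applies. ∎

### 3.3 Reconstruction algorithms

**Lemma 8.** *Let $\mathcal W$ be a space of series of dimension at most $d$. Suppose each nonzero member is nonzero on some word of length at most $T$. Let $\mathcal T$ consist of the prefixes of $d$ random patterns of length $T$. With probability at least $1-dT/|S|$, the map $g\mapsto(g(t))_{t\in\mathcal T}$ is injective on $\mathcal W$.*

**Proof.** Let $g_1,\dots,g_r$ be a basis. There are words $w_1,\dots,w_r$ of length at most $T$ with $\det(g_i(w_j))\neq0$. Replace $w_j$ by the prefix of length $|w_j|$ of the $j$-th random pattern. The determinant becomes a nonzero polynomial of degree at most $dT$. ∎

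Both algorithms use the following procedure. Its inputs are $U$, $V$, a bound $d\ge|U^+||V^+|$, and a length $T$ as in Lemma 8 for $\mathcal W=f[U^+,V^+]$.

1. Draw $\mathcal T$. Query the table of values $f(utv)$, with rows $(u,v)\in U^+\times V^+$ and columns $t\in\mathcal T$.
2. Check whether the rows in $(U\times V^+)\cup(U^+\times V)$ span all rows. If they do not, report failure.
3. Choose a basis $y_1,\dots,y_r$ among those rows. Choose columns $t_1,\dots,t_r$ such that $H=(y_i(t_j))$ is invertible.
4. For each $y_i$ taken from $U\times V^+$, set row $i$ of $A_a$ to $(y_i(at_j))_j\,H^{-1}$. For each remaining $y_i$, set row $i$ of $B_b$ to $(y_i(t_jb))_j\,H^{-1}$. Set all other rows to zero.
5. Return this grammar, with $c=(y_i(\varepsilon))_i$ and $\alpha=(f(t_j))_j\,H^{-1}$.

All values used in steps 4 and 5 appear in the table. In the event of Lemma 8, the linear relations among the rows are exactly the relations among the series $f[u,v]$. In that event, step 2 passes if and only if $(U,V)$ is closed, and the output is then the grammar of Lemma 2, which generates $f$.

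**Theorem 1.** *There is a randomized algorithm that, under Assumption 1, makes $\mathrm{poly}(m,n,s)$ non-adaptive queries and field operations, and with probability at least $1-\mathrm{poly}(m,n,s)/|S|$ returns a skew circuit of size $O(m^3n^9s^4)$ that computes $f$.*

**Proof.** Take any $\Gamma\ge\gamma(f)$. Draw $U,V$ of the form in Proposition 1 at random. Each has at most $\Gamma n+1$ members, so we may take $d=(m+1)^2(\Gamma n+1)^2$. By Lemma 4, the pair is closed except with probability $(2n+2)d/|S|$.

Run the procedure with $T=n$. It errs with probability at most $nd/|S|$. Its grammar has size at most $2(m+1)(\Gamma n+1)^2$. Lemma 1 converts the grammar into a skew circuit for $f$ of size

$$O(m^3n^5\Gamma^4). \tag{5}$$

By Lemma 5 we may take $\Gamma=(s+1)(n+1)$. ∎

**Theorem 2.** *There is a randomized algorithm that, under Assumption 2, makes $\mathrm{poly}(m,k)$ non-adaptive queries of length $\mathrm{poly}(m,k)$ and $\mathrm{poly}(m,k)$ field operations, and with probability at least $1-\mathrm{poly}(m,k)/|S|$ returns a grammar of size $\mathrm{poly}(m,k)$ that agrees with $f$ on every word.*

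**Proof.** Draw $V$ as in Section 3.2.2. For each $p=0,\dots,D$, let $U_p$ consist of the suffixes of $D$ random patterns of length $p$. Run the procedure on $(U_p,V)$ with $T=T\big(k(|\tilde U_p|+|\tilde V|)\big)$. This length is polynomial in $m$ and $k$, and it is valid by Lemma 7. Return the first grammar found.

By Lemma 8 and a union bound, all $D+1$ runs decide closedness correctly, and any grammar they return is correct. By Lemma 6, Proposition 2 and Lemma 4, at least one pair is closed. Each of these statements fails with probability at most $\mathrm{poly}(m,k)/|S|$. No query depends on an earlier answer. ∎

#### Choice of field

Over $\mathbb Q$, take $S=\{1,\dots,N\}$ with $N$ polynomially large. The computation is Gaussian elimination on the answers, so its bit complexity is polynomial in their size.

If $K$ is a small finite field, work in an extension $K'$ of logarithmic degree $e$. A matrix over $K'$ can be represented by a matrix over $K$ that is $e$ times larger, so the matrix black box over $K$ suffices. A grammar of size $r$ over $K'$ that generates a $K$-valued series gives one of size $re$ over $K$: regard $(K')^r$ as $K^{re}$, and compose $\alpha$ with a $K$-linear map $K'\to K$ that fixes $1$.

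## 4 Test for a small skew circuit

We now drop Assumption 1. Let $K$ be infinite, and let $f$ be any polynomial of degree at most $n$. Write $s(f)$ for the size of its smallest skew circuit.

**Theorem 3.** *We have*

$$\gamma(f)\le(n+1)\big(s(f)+1\big)\qquad\text{and}\qquad s(f)=O\big(m^3n^5\gamma(f)^4\big).$$

**Proof.** The first bound is Lemma 5. The derivation of (5) used only that $\deg f\le n$ and $\Gamma\ge\gamma(f)$. Taking $\Gamma=\gamma(f)$ and $S$ large gives the second. ∎

So one rank argument proves every lower bound for skew circuits, up to a polynomial. The argument is also efficient.

Fix $\Gamma$. For each shape $(p,q)$ with $p+q\le n$, draw a random $\Gamma$-grid. Evaluate its entries on all prefixes of $\Gamma^2$ further random patterns of length $n$. *Reject* if, for some shape, the resulting $\Gamma^2$ rows are independent.

**Proposition 3.** *The test uses $\mathrm{poly}(m,n,\Gamma)$ queries and operations. It never rejects if $\gamma(f)\le\Gamma$. If $\gamma(f)>\Gamma$, it rejects with probability at least $1-n\Gamma^2/|S|$.*

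**Proof.** Dependent series give dependent rows, so the test does not reject when $\gamma(f)\le\Gamma$.

If $\gamma(f)>\Gamma$, some grid has independent entries. They then form an invertible matrix on some $\Gamma^2$ words of length at most $n$. Replace the grid by the random grid of the same shape, and the words by prefixes of the random patterns as in Lemma 8. The determinant becomes a nonzero polynomial of degree at most $n\Gamma^2$. ∎

As a check, let $\mathrm{Pal}=\sum_{w\in\Sigma^h}x_wx_{w^R}$, where $w^R$ is the reversal of $w$, and let $f=\mathrm{Pal}^2$. For words $u,v$ of length $h$, the series $f[u,v]$ is the monomial $x_{u^R}x_{v^R}$. These $m^{2h}$ monomials are distinct, so $\gamma(f)>m^h$ and $s(f)+1>m^h/(4h+1)$. This agrees with the exponential lower bound of Limaye, Malod and Srinivasan (2016) for the same polynomial.

## 5 Applications

### 5.1 Approximating the smallest skew circuit

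**Corollary 1.** *Let $K$ be infinite, and let $f$ be a polynomial of degree at most $n$, given by a black box. With probability at least $2/3$, one can find a skew circuit for $f$ of size $O(m^3n^9s(f)^4)$, using $\mathrm{poly}(m,n,s(f))$ queries and operations. No bound on $s(f)$ is needed in advance.*

**Proof.** Run the test for $\Gamma=1,2,\dots$, with $|S|\ge12n\Gamma^4$ in round $\Gamma$, until it does not reject. It stops by round $\gamma(f)$. It stops earlier with probability at most $\sum_\Gamma1/(12\Gamma^2)<1/6$. Then run the algorithm of Theorem 1 with this $\Gamma$ and error at most $1/6$. Apply (5) and Lemma 5. ∎

In particular, take a general noncommutative circuit of polynomial degree whose polynomial happens to have a small skew circuit. It can be converted efficiently into a small skew circuit.

### 5.2 Limits of skew circuits

**Corollary 2.** *Let $K$ be algebraically closed. Suppose $f$ lies in the Zariski closure of the set of polynomials of degree at most $n$ that have skew circuits of size at most $s$. Then $s(f)=O(m^3n^9s^4)$.*

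**Proof.** The condition $\gamma(f)\le(s+1)(n+1)$ is the vanishing of a family of minors. Each minor is a polynomial in the coefficients of $f$, so the condition is closed. Apply both halves of Theorem 3. ∎

### 5.3 Probabilistic linear grammars

Let $f$ be the distribution of the sentence produced by a probabilistic linear grammar, and take $S\subset[0,1]$. A query $f(\ell_1\cdots\ell_p)$ is then the probability that the sentence has length $p$ and passes $p$ independent filters, where filter $i$ accepts letter $a$ with probability $\ell_i(a)$.

By Theorem 2, polynomially many exact probabilities of this kind suffice to compute, in polynomial time, a weighted linear grammar for the whole distribution. No rank, separation or unambiguity condition is needed. The weights of the output may be negative.

## 6 Conclusion

Skew circuits can have exponential Hankel rank, so the learning algorithms for branching programs do not apply to them. Contracting both ends of a monomial restores enough linear structure. A dimension count and the symmetry of a generic grid turn that structure into grammar rules. This gives polynomial-time reconstruction of skew circuits and of weighted linear grammars, together with a rank characterization of skew circuit size.

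Three questions remain. We do not know whether word queries and counterexamples can replace matrix queries. We have not derandomized the choice of patterns. Finally, the method does not reach products of two skew circuits, whose grid number can be exponential, as $\mathrm{Pal}^2$ shows.

## References

Angluin, D. (1987). Learning regular sets from queries and counterexamples. *Information and Computation*, 75:87–106.

Bailly, R., Carreras, X., Luque, F. M., and Quattoni, A. (2013). Unsupervised spectral learning of WCFG as low-rank matrix completion. *Proc. EMNLP*.

Beimel, A., Bergadano, F., Bshouty, N. H., Kushilevitz, E., and Varricchio, S. (2000). Learning functions represented as multiplicity automata. *Journal of the ACM*, 47:506–530.

Bhardwaj, S., Lakhani, F., Mukhopadhyay, P., Saptharishi, R., Shastri, P., and Sinhababu, A. K. (2026). Hitting sets from derivations: Waring rank and noncommutative ABPs. arXiv:2609.34436.

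Bogdanov, A. and Wee, H. (2005). More on noncommutative polynomial identity testing. *Proc. CCC*.

Carlyle, J. W. and Paz, A. (1971). Realizations by stochastic finite automata. *Journal of Computer and System Sciences*, 5:26–40.

de la Higuera, C. and Oncina, J. (2002). Inferring deterministic linear languages. *Proc. COLT*.

*Exponential lower bounds for non-commutative circuits* (2026). arXiv:2612.06725.

Fliess, M. (1974). Matrices de Hankel. *Journal de Mathématiques Pures et Appliquées*, 53:197–222.

Forbes, M. A. and Shpilka, A. (2013). Quasipolynomial-time identity testing of non-commutative and read-once oblivious algebraic branching programs. *Proc. FOCS*.

Fornasini, E. and Marchesini, G. (1978). Doubly-indexed dynamical systems: state-space models and structural properties. *Mathematical Systems Theory*, 12:59–72.

Harju, T. and Karhumäki, J. (1991). The equivalence problem of multitape finite automata. *Theoretical Computer Science*, 78:347–355.

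Hsu, D., Kakade, S. M., and Zhang, T. (2012). A spectral algorithm for learning hidden Markov models. *Journal of Computer and System Sciences*, 78:1460–1480.

Hu, Y. (2008). Identification and estimation of nonlinear models with misclassification error using instrumental variables: a general solution. *Journal of Econometrics*, 144:27–61.

Hyafil, L. (1977). The power of commutativity. *Proc. FOCS*.

Klivans, A. and Shpilka, A. (2006). Learning restricted models of arithmetic circuits. *Theory of Computing*, 2:185–206.

Lagarde, G., Malod, G., and Perifel, S. (2019). Non-commutative computations: lower bounds and polynomial identity testing. *Chicago Journal of Theoretical Computer Science*.

Limaye, N., Malod, G., and Srinivasan, S. (2016). Lower bounds for non-commutative skew circuits. *Theory of Computing*, 12(12):1–38.

Marušić, I. and Worrell, J. (2015). Complexity of equivalence and learning for multiplicity tree automata. *Journal of Machine Learning Research*, 16:2465–2500.

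Nisan, N. (1991). Lower bounds for non-commutative computation. *Proc. STOC*.

Raz, R. and Shpilka, A. (2005). Deterministic polynomial identity testing in non-commutative models. *Computational Complexity*, 14:1–19.

Sakakibara, Y. (1990). Learning context-free grammars from structural data in polynomial time. *Theoretical Computer Science*, 76:223–242.

Takada, Y. (1988). Grammatical inference for even linear languages based on control sets. *Information Processing Letters*, 28:193–199.

Worrell, J. (2013). Revisiting the equivalence problem for finite multitape automata. *Proc. ICALP*.
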